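\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,thmtools,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{Slice and non-slice 2-links in simply-connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a link of nullhomologous 2-spheres in a closed simply-connected 4-manifold is slice if and only if its group has the lower central quotients of a free group. When the 4-manifold is definite this condition always holds; in particular, every 2-link in $S^4$ is slice. When it is indefinite, there are infinitely many locally flat links with unknotted components, no two of which are concordant in any $\Z$-homology cobordism. The main step is a proof of the Strong Parafree Conjecture.
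\end{abstract}

\maketitle

\section{Introduction}

A \emph{2-link} in a 4-manifold $X$ is an ordered, oriented, locally flat union of disjoint 2-spheres. Two 2-links are \emph{concordant} if they cobound disjoint copies of $S^2\times[0,1]$ in $X\times[0,1]$, and a 2-link is \emph{slice} if it is concordant to an unlink. A slice link is \emph{nullhomologous}, meaning that each component represents zero in $H_2(X)$. For knots there is no further obstruction, by work of Kervaire in $S^4$ and of Sunukjian in general.

\begin{theorem}[\cite{Ker65,Sun15}]
A nullhomologous 2-sphere in a closed simply-connected 4-manifold is slice.
\end{theorem}

The corresponding problem for links has remained open even in the 4-sphere (see \cite{Coc84} and \cite[Problem 4.40]{K3}).

\begin{question}\label{q:slice}
Must a 2-link in $S^4$ be slice?
\end{question}

\noindent Cochran \cite{Coc84,Coc87} gave sufficient conditions in terms of the link group, Le Dimet \cite{LD88} translated the question into homotopy theory, and Bartels and Teichner \cite{BT99} answered its analogue for link homotopy. Recently, Miller and Stees found that the answer is negative in a different 4-manifold.

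\begin{theorem}[{\cite[Theorem 1.4]{MS26}}]\label{thm:MS}
There are infinitely many smooth, nullhomologous, 2-component 2-links in $S^2\times S^2$, no two of which are concordant in a topological $\Z$-homology cobordism.
\end{theorem}

They note that their construction applies to many other 4-manifolds but says nothing about $S^4$. We determine exactly which simply-connected 4-manifolds contain such links. The zero intersection form counts as definite.

\begin{restatable}{theorem}{main}\label{thm:main}
Let $X$ be a closed, oriented, simply-connected topological 4-manifold.
\begin{enumerate}[label=(\arabic*)]
\item If $X$ is definite, then every nullhomologous 2-link in $X$ is slice. If $X$ and the link are smooth, then it is smoothly slice.
\item If $X$ is indefinite, then for each $m\geq2$ there are infinitely many nullhomologous $m$-component 2-links in $X$, all of whose proper sublinks are unlinks, such that none is $\Z$-homology concordant to another or to the unlink. These links can be chosen smooth if $X$ is smooth and contains a smooth, homologically essential 2-sphere of square zero.
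\end{enumerate}
\end{restatable}

\noindent Part (2) contains Theorem~\ref{thm:MS}, and part (1) answers Question~\ref{q:slice}.

\begin{corollary}\label{cor:S4}
The components of any smooth (resp.\ locally flat) 2-link in $S^4$ bound disjoint smooth (resp.\ locally flat) 3-balls in $B^5$.
\end{corollary}

The links of Miller and Stees are detected by the lower central quotients $\pi/\gamma_k\pi$ of their groups. Behind part (1) is the fact that this obstruction to sliceness is complete.

\begin{theorem}\label{thm:criterion}
Let $\Sigma$ be a nullhomologous $m$-component 2-link with group $\pi$ in a closed simply-connected 4-manifold $X$, and let $F$ be free of rank $m$. Then $\Sigma$ is slice if and only if $\pi/\gamma_k\pi\cong F/\gamma_kF$ for all $k$. This holds in both the smooth and the topological category.
\end{theorem}

The proof rests on a result in group theory. A group is \emph{parafree} if it is residually nilpotent and has the same lower central quotients as a free group \cite{Bau67}. Baumslag's Parafree Conjecture predicts that $H_2(G)=0$ for every finitely generated parafree group $G$, and its strong form adds that $\cd G\leq2$. The bearing of these conjectures on link concordance was pointed out by Cochran \cite{Coc87}. We also need $G$ to be finitely presented, which was likewise unknown.

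\begin{theorem}\label{thm:parafree}
A finitely generated parafree group $G$ is virtually free-by-cyclic. It is finitely presented, $\cd G\leq2$, and $H_k(G;\Z)=0$ for all $k\geq2$.
\end{theorem}

The closest earlier work is that of Fisher and Klinge \cite{FK24}, who used Novikov rings to show that finitely generated parafree groups satisfying the strong conjecture are coherent and virtually free-by-cyclic; see also \cite{FLS26}. The one-relator case of the conjecture is treated in \cite{Koc26}, and its analogues for Lie rings and associative algebras are false \cite{IM26}. We too use Novikov rings, through a theorem of Kielak \cite{Kie20}. The new ingredient is a Novikov-valued derivation to which Stallings' theorem on ends can be applied. This removes the need to assume anything about cohomological dimension or finite presentability.

Section~\ref{sec:background} collects the results we use, and Section~\ref{sec:parafree} proves Theorem~\ref{thm:parafree}. In Section~\ref{sec:links} we prove Theorem~\ref{thm:criterion} by surgery, treat definite and indefinite manifolds in turn, and deduce Theorem~\ref{thm:main}. We end by discussing the smoothness hypothesis in part (2) and by extending Corollary~\ref{cor:S4} to all even dimensions.

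\subsection*{Notation}
We write $\nu Y$ and $E_Y$ for a tubular neighborhood and the exterior of a submanifold $Y$. Homology is integral unless stated otherwise. The lower central series begins with $\gamma_1\pi=\pi$, and $\gamma_\omega\pi=\bigcap_k\gamma_k\pi$.

\section{Background}\label{sec:background}

\subsection{Background on concordance of 2-links}

If the components of $\Sigma\times\{0\}$ bound disjoint 3-balls in $X\times[0,1]$, then $\Sigma$ is slice: puncture the balls and tube the punctures to $X\times\{1\}$. A \emph{$\Z$-homology concordance} is a concordance in a topological $\Z$-homology cobordism from $X$ to itself. In the topological category we use the standard facts about normal bundles, transversality and surgery in dimensions 4 and 5 \cite{FQ90}. We also need the following two theorems.

\begin{theorem}[Kreck \cite{Kre01}]\label{thm:kreck}
In either category, an $h$-cobordism between closed simply-connected 4-manifolds is determined rel boundary by the isometry of intersection forms that it induces. In particular, an $h$-cobordism from $X$ to $X$ inducing the identity is isomorphic to $X\times[0,1]$ rel boundary.
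\end{theorem}

\begin{theorem}[Lee--Wilczy\'nski \cite{LW93}; see also \cite{HK93}]\label{thm:LW}
Let $X$ be a closed, oriented, simply-connected 4-manifold, and let $0\neq x\in H_2(X)$ have divisibility $d$. Suppose that
\[b_2(X)\geq\max_{0\leq j<d}\left|\sigma(X)-\frac{2j(d-j)}{d^2}\,x\cdot x\right|\]
and, if $x$ is characteristic, that $\mathrm{ks}(X)\equiv(\sigma(X)-x\cdot x)/8\pmod 2$. Then $x$ is represented by a locally flat 2-sphere.
\end{theorem}

\subsection{Background on lower central quotients}\label{subsec:lcs}

Let $\Sigma$ be a nullhomologous $m$-component 2-link in a closed simply-connected 4-manifold $X$. Its normal bundle is trivial, and its meridians normally generate $\pi=\pi_1(E_\Sigma)$ and form a basis of $H_1(\pi)\cong\Z^m$. A choice of meridians gives a map $F\to\pi$ from the free group of rank $m$, and the induced map $F/\gamma_kF\to\pi/\gamma_k\pi$ is onto. Finitely generated nilpotent groups are Hopfian, so this map is an isomorphism whenever its source and target are abstractly isomorphic.

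\begin{definition}
The \emph{depth} of $\Sigma$ is $\delta(\Sigma)=\sup\{k:\pi/\gamma_k\pi\cong F/\gamma_kF\}$.
\end{definition}

The unlink has infinite depth. By Stallings' theorem \cite{Sta65}, the groups $\pi/\gamma_k\pi$ are invariants of $\Z$-homology concordance \cite[Proposition 2.4]{MS26}, and hence so is $\delta$.

Fix a prime $p$ for the rest of the paper. For a finitely generated group $G$, set
\[G^{(0)}=G,\qquad G^{(i+1)}=(G^{(i)})^p\,[G^{(i)},G^{(i)}].\]
Each $G/G^{(i)}$ is a finite $p$-group, and every map from $G$ to a finite $p$-group kills some $G^{(i)}$. Call a homomorphism of finitely generated groups a \emph{$p$-equivalence} if it induces isomorphisms on all these quotients, that is, on pro-$p$ completions. Its restriction to the $i$th terms of the series is then a $p$-equivalence as well. A homomorphism that is onto on $H_1(-;\Fp)$ is onto on all these quotients. Recall also that $F/\gamma_kF$ is torsion-free and residually a finite $p$-group.

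\subsection{Background on Novikov rings}

Let $\psi\colon G\to\Z$ be a surjection with kernel $H$, and choose $t$ with $\psi(t)=1$. The \emph{Novikov rings} of $\psi$ consist of the formal series
\[\Lambda_+=\Big\{\sum_{j\geq j_0}a_jt^j\Big\},\qquad\Lambda_-=\Big\{\sum_{j\leq j_0}a_jt^j\Big\}\qquad(a_j\in\Q H,\ j_0\in\Z).\]
Both contain $\Lambda=\Q G$. We say that $a_jt^j$ has \emph{degree} $j$.

A \emph{RFRS chain} is a sequence $G=G_0\geq G_1\geq\cdots$ of finite-index normal subgroups with trivial intersection such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$.

\begin{theorem}[Kielak \cite{Kie20}]\label{thm:kielak}
Let $G\neq1$ be finitely generated with RFRS chain $(G_i)$, and suppose that $J\in M_n(\Z G)$ acts injectively on $\ell^2(G)^n$. Then there are an index $i$ and a surjection $\psi\colon G_i\to\Z$ such that $J$, viewed as an endomorphism of the free $\Q G_i$-module $(\Q G)^n$, becomes invertible over both Novikov rings of $\psi$.
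\end{theorem}

This is \cite[Theorem 5.2]{Kie20} for the two-term complex defined by $J$, with $\psi$ obtained from a rational point of the antipodally symmetric open set provided there. That statement speaks only of a finite-index subgroup. The subgroup is supplied by \cite[Theorem 4.13]{Kie20} and is a term of the given chain; see also \cite[Theorem 5.4]{Fis25}, and \cite{OS24} for another approach.

We use four more classical results.
\begin{itemize}
\item (L\"uck \cite{Luc94}.) Let $(G_i)$ be a descending chain of finite-index normal subgroups with trivial intersection. If $J\in M_n(\Z G)$ acts injectively on every $\Q[G/G_i]^n$, then it acts injectively on $\ell^2(G)^n$.
\item (Stallings \cite{Sta68}.) A finitely generated torsion-free group $B$ with $H^1(B;\Q B)\neq0$ is infinite cyclic or a nontrivial free product.
\item (Dunwoody \cite{Dun79}.) A torsion-free group $H$ is free if the augmentation ideal of $\Q H$ is projective.
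\item (Feighn--Handel \cite{FH99}.) If $H$ is free of any rank, then finitely generated subgroups of $H\rtimes\Z$ are finitely presented.
\end{itemize}

\section{Parafree groups}\label{sec:parafree}

In this section we prove Theorem~\ref{thm:parafree}. We first pass to a finite-index subgroup on which Fox calculus extends to a derivation with values in Novikov rings. One Novikov ring is enough to show that the kernel of the associated character is locally free, and the two together show that it is free.

\subsection{Passing to a finite-index subgroup}

\begin{definition}\label{def:model}
Let $G$ be residually a finite $p$-group. A \emph{model} for $G$ consists of a free group $\Phi$ with basis $x_1,\dots,x_m,y_1,\dots,y_n$, a surjection $\Phi\to G$, and elements $r_1,\dots,r_n$ of its kernel, such that
\begin{enumerate}[label=(\alph*)]
\item the map $F=\langle x_1,\dots,x_m\rangle\to G$ is a $p$-equivalence, and
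\item the Fox matrix $J=(\partial r_j/\partial y_l)\in M_n(\Z G)$ has augmentation invertible mod $p$.
\end{enumerate}
\end{definition}

The $r_j$ need not present $G$. Put $\Gamma=\Phi/\ncl{r_1,\dots,r_n}$. By (b), $F\to\Gamma$ is onto on $H_1(-;\Fp)$. By (a), it follows that $F\to\Gamma$ and $\Gamma\to G$ are both $p$-equivalences. Hence
\begin{equation}\label{eq:factor}
\text{every homomorphism from $\Gamma$ to a finite $p$-group factors through $G$.}
\end{equation}

\begin{lemma}\label{lem:model}
Let $G\neq1$ be finitely generated and parafree. Then some $G^{(i)}$ has a model and a surjection $\psi\colon G^{(i)}\to\Z$ such that the matrix of the model is invertible over both Novikov rings of $\psi$.
\end{lemma}

\begin{proof}
The group $G$ is torsion-free and residually a finite $p$-group, because its lower central quotients are. Choose $x_1,\dots,x_m\in G$ giving a basis of $H_1(G)$. As in Section~\ref{subsec:lcs}, the resulting map $F\to G$ is an isomorphism on lower central quotients, so it is a $p$-equivalence. Extend to a generating set by adding $y_1,\dots,y_n\in[G,G]$. Then $y_l=w_l$ in $G$ for some $w_l\in[\Phi,\Phi]$. With $r_l=y_lw_l^{-1}$ we obtain a model whose matrix $J$ augments to the identity.

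The ring $\Fp[G/G^{(i)}]$ is local, so $J$ is invertible over it. In particular $J$ acts injectively on $\Q[G/G^{(i)}]^n$, and by L\"uck's theorem it acts injectively on $\ell^2(G)^n$. Next, $F^{(i)}\to G^{(i)}$ is a $p$-equivalence and $F^{(i)}$ is free, so $H_1(G^{(i)})$ has no $p$-torsion. Therefore $(G^{(i)})$ is a RFRS chain, and Theorem~\ref{thm:kielak} provides $i$ and $\psi$.

It remains to find the model. Let $Y$ be the presentation complex of $\Gamma$, and let $\Theta\subset Y$ be the rose on the $x_k$. In the cover of $Y$ with deck group $G/G^{(i)}$, the preimage of $\Theta$ is a connected graph with fundamental group $F^{(i)}$. Collapse a maximal tree of this graph. The remaining edges of the graph, the lifts of the $y_l$, and the lifts of the 2-cells give the data of Definition~\ref{def:model} for $G^{(i)}$, and (a) holds. The new Fox matrix is $J$ viewed over $\Z G^{(i)}$, since both describe the boundary map of the pair $(Y,\Theta)$ lifted to the $G$-cover. Its augmentation is the matrix of $J$ acting on $\Z[G/G^{(i)}]^n$, which is invertible mod $p$. Thus (b) holds.
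\end{proof}

Until the end of Section~\ref{subsec:free}, we write $G$ for the subgroup given by Lemma~\ref{lem:model}, and $m,n,F,\Gamma,J$ for the data of its model. We put $H=\ker\psi$ and $R=\Q H$.

\subsection{A derivation with values in the Novikov rings}

A \emph{derivation} from a group to a left module is a map satisfying $\partial(gh)=\partial g+g\,\partial h$. Let $e_1,\dots,e_m$ be the standard basis of row vectors.

\begin{proposition}\label{prop:derivation}
There are derivations $\partial_\pm\colon G\to\Lambda_\pm^m$ with $\partial_\pm x_k=e_k$ for all $k$. Moreover,
\[\partial_+h\notin(h-1)\Lambda_+^m\qquad\text{for every }h\in H\setminus\{1\}.\]
\end{proposition}

\begin{proof}
We construct $\partial=\partial_+$; replacing $\psi$ by $-\psi$ gives $\partial_-$. For $w\in\Phi$, let $D_xw\in\Lambda^m$ and $D_yw\in\Lambda^n$ be the rows of Fox derivatives with respect to the $x_k$ and the $y_l$. Let $J'$ be the $n\times m$ matrix with rows $D_xr_j$, and define
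\[\partial w=D_xw-(D_yw)\,J^{-1}J'\in\Lambda_+^m.\]
This is a derivation on $\Phi$ with $\partial x_k=e_k$ and $\partial r_j=0$, so it descends to $\Gamma$. We must show that it descends to $G$.

Fix $i\geq0$ and put $P=G/G^{(i)}$. The rule $g\mapsto\bar g\,\tau^{\psi(g)}$ defines a ring homomorphism
\[\theta_i\colon\Lambda_+\longrightarrow\Q((\tau))[P].\]
Let $\cO\subset\Q(\tau)\subset\Q((\tau))$ be the localization of $\Z[\tau]$ at the maximal ideal $(p,\tau-1)$, and let $\fm$ be its maximal ideal. Since $P$ is a $p$-group, $\cO[P]$ is a local ring with residue field $\Fp$. By condition (b), $\theta_i(J)$ is invertible over $\cO[P]$. By uniqueness of inverses, $\theta_i(J^{-1})$ has entries in $\cO[P]$. Therefore $\theta_i\partial$ takes values in $\cO[P]^m$.

For $s\geq1$, let $U_s$ be the group of units with residue 1 in the finite local ring $A_s=(\cO/\fm^s)[P]$. Reducing $w\mapsto(\theta_i\partial w,\theta_iw)$ modulo $\fm^s$ gives a homomorphism
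\[\rho_s\colon\Gamma\longrightarrow A_s^m\rtimes U_s\]
to a finite $p$-group. If $w\in\ker(\Gamma\to G)$, then $\rho_s(w)=1$ for all $s$ by \eqref{eq:factor}. Since $\bigcap_s\fm^s=0$, we get $\theta_i\partial w=0$. The maps $\theta_i$ are jointly injective, because each coefficient of a Novikov series involves finitely many group elements and these remain distinct in $G/G^{(i)}$ for large $i$. Hence $\partial w=0$, and $\partial$ descends to $G$.

Now let $1\neq h\in H$, and choose $i$ with $h\in G^{(i)}\setminus G^{(i+1)}$. For this $i$, consider
\[\rho_1\colon G\longrightarrow\Fp[P]^m\rtimes P.\]
Its restriction to $F$ is given by the ordinary Fox derivatives mod $p$. On $F^{(i)}$ it is the composite
\[F^{(i)}\longrightarrow H_1(\widetilde\Theta;\Fp)\subset C_1(\widetilde\Theta;\Fp)=\Fp[P]^m,\]
where $\widetilde\Theta$ is the $P$-cover of the rose. So $\rho_1|_F$ has kernel exactly $F^{(i+1)}$. Also, $\rho_1$ maps $G^{(i)}$ into the elementary abelian group $\Fp[P]^m$, so it kills $G^{(i+1)}$. As $F/F^{(i+1)}\cong G/G^{(i+1)}$, we conclude that $\ker\rho_1=G^{(i+1)}$.

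Thus $\rho_1(h)\neq1$. Since $h$ is trivial in $P$, this means that $\theta_i\partial h\neq0$. On the other hand $\theta_i(h)=1$, so $\theta_i$ vanishes on $(h-1)\Lambda_+^m$.
\end{proof}

\subsection{The kernel is free}\label{subsec:free}

\begin{lemma}\label{lem:locfree}
Every finitely generated subgroup of $H$ is free.
\end{lemma}

\begin{proof}
Let $1\neq B\leq H$ be finitely generated, and suppose that $H^1(B;\Q B)=0$. Since $R$ is a free $\Q B$-module and $B$ is finitely generated, $H^1(B;R)=0$. For $b\in B$ write $\partial_+b=\sum_jd_j(b)t^j$. Each $d_j\colon B\to R^m$ is a derivation, so $d_j(b)=(b-1)u_j$ for some $u_j\in R^m$ independent of $b$. Looking at a finite generating set of $B$, we see that $d_j=0$ for all $j$ less than some $j_0$. Then $u=\sum_{j\geq j_0}u_jt^j$ lies in $\Lambda_+^m$, and $\partial_+b=(b-1)u$ for all $b\in B$. This contradicts Proposition~\ref{prop:derivation}.

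By Stallings' theorem, every nontrivial finitely generated subgroup of $H$ is therefore infinite cyclic or a nontrivial free product. The lemma follows from Grushko's theorem by induction on the number of generators.
\end{proof}

Local freeness is not enough: the group $\Z[1/6]\rtimes_{2/3}\Z$ is finitely generated but not finitely presented. The next argument uses both Novikov rings, as in Ranicki's criterion for finite domination \cite{Ran95} and Fisher's work on kernels of characters \cite{Fis24}.

\begin{proposition}\label{prop:free}
The group $H$ is free.
\end{proposition}

\begin{proof}
We first show that $C=\Lambda^n/\Lambda^nJ$ is finitely generated over $R$. Truncating the two inverses of $J$ far enough out gives matrices $Q_\pm\in M_n(\Lambda)$ such that $E_+=1-Q_+J$ has only terms of positive degree and $E_-=1-Q_-J$ has only terms of negative degree. Let $c$ bound the absolute values of these degrees. In $C$ we have $v=vE_\pm$ for all $v\in\Lambda^n$. Repeatedly raising terms of negative degree and lowering terms of degree greater than $c$, we can represent any element of $C$ using only degrees $0,\dots,c$. So $C$ is finitely generated over $R$.

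Let $I\subset\Lambda$ be the augmentation ideal. The derivations define $\Lambda$-linear maps $\partial_\pm\colon I\to\Lambda_\pm^m$ by $g-1\mapsto\partial_\pm g$. Define $\iota\colon\Lambda^m\to I$ by $e_k\mapsto x_k-1$, so that $\partial_\pm\iota$ is the inclusion $\Lambda^m\subset\Lambda_\pm^m$. The module $I/\iota\Lambda^m$ is generated by the elements $y_l-1$. The fundamental formula of Fox calculus, applied to the $r_j$, shows that it is a quotient of $C$. Hence
\[I=\iota\Lambda^m+N\]
for a finitely generated $R$-submodule $N$.

Choose $a\geq0$ such that $\partial_+N$ has no terms of degree less than $-a$ and $\partial_-N$ has no terms of degree greater than $a$. Write $\Lambda^m=L_{\rm in}\oplus L_{\rm out}$, where $L_{\rm in}$ consists of the degrees $|j|\leq a$ and $L_{\rm out}$ of the degrees $|j|>a$. Define an $R$-linear map $\varrho\colon I\to L_{\rm out}$ by
\[\varrho(v)=(\text{terms of $\partial_+v$ of degree}<-a)+(\text{terms of $\partial_-v$ of degree}>a).\]
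Both sums are finite. The map $\varrho\iota$ is the identity on $L_{\rm out}$, and $\varrho$ vanishes on $N'=N+\iota L_{\rm in}$. Therefore
\[I=N'\oplus\iota L_{\rm out},\]
where $N'$ is finitely generated and $\iota L_{\rm out}$ is free over $R$.

We also have $I=I_H\oplus\bigoplus_{j\neq0}R(t^j-1)$, where $I_H$ is the augmentation ideal of $R$. The ideal $I_H$ is the directed union of the submodules $RI_B\cong R\otimes_{\Q B}I_B$, where $B$ ranges over finitely generated subgroups of $H$. These submodules are free by Lemma~\ref{lem:locfree}. So $N'$ lies in a free submodule of $I$. Being a summand of $I$, it is a summand of that submodule, and hence is projective. It follows that $I$, and then $I_H$, is projective over $R$. By Dunwoody's theorem, $H$ is free.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:parafree}}

\begin{proof}
Let $G\neq1$ be finitely generated and parafree, and let $G'$ be the finite-index subgroup given by Lemma~\ref{lem:model}. By Proposition~\ref{prop:free}, $G'=H\rtimes\Z$ with $H$ free. By Feighn--Handel, $G'$ is finitely presented, and so is $G$. Since $\cd G'\leq2$ and $G$ is torsion-free, Serre's theorem \cite[VIII.3.1]{Bro82} gives $\cd G\leq2$. Thus $H_k(G)=0$ for $k\geq3$, and $H_2(G)$ is torsion-free. By transfer, it suffices to prove that $H_2(G';\Q)=0$.

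Consider $\mathcal A=H_1(H;\Q)$, a finitely generated module over the principal ideal domain $\Q[t^{\pm1}]$. Let $m$ be the number of generators $x_k$ in the model for $G'$, so that $b_1(G')=m$ by condition (a). The Wang sequence gives
\[H_2(G';\Q)\cong\ker(t-1\colon\mathcal A\to\mathcal A),\qquad\dim_\Q\mathcal A/(t-1)\mathcal A=m-1.\]
The coordinates of $\theta_0\partial_+$ are $m$ linearly independent derivations $G'\to\Q(\tau)$, and the inner derivations form a line. Hence $\operatorname{rank}\mathcal A=\dim H^1(G';\Q(\tau))\geq m-1$. By the structure theorem for modules over a principal ideal domain,
\[\dim\ker(t-1)=\dim\mathcal A/(t-1)\mathcal A-\operatorname{rank}\mathcal A\leq0.\qedhere\]
\end{proof}

\section{Slice and non-slice 2-links}\label{sec:links}

Throughout this section, $X$ is a closed, oriented, simply-connected 4-manifold. Given a nullhomologous $m$-component 2-link $\Sigma\subset X$, let $T$ be obtained from $X\times[0,1]$ by attaching 3-handles along $\Sigma\times\{1\}$. This is a cobordism from $X$ to the result $M$ of surgery on $\Sigma$, and $\pi_1(M)=\pi$. The components of $\Sigma\times\{0\}$ bound disjoint 3-balls in $T$, namely the extended cores of the handles. Upside down, $T$ is built from $M$ by attaching 2-handles along the meridians.

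\subsection{Slicing links of infinite depth}

The plan of mapping $M$ to a group with little homology and then doing surgery on a bordism is that of Kervaire \cite{Ker65} and Cochran \cite{Coc84}. We keep track of $H_2(X)$ by the method of Kreck \cite{Kre01}. The argument is the same in the smooth and topological categories.

Let $Z=K(H_2(X),2)$, a product of copies of $\mathbb{CP}^\infty$, and let $g\colon X\to Z$ induce the identity on $H_2$. Choose a complex line bundle $\lambda$ over $Z$ with $g^*w_2(\lambda)=w_2(X)$. A \emph{$\lambda$-manifold} is an oriented manifold $N$ with a map $g\colon N\to Z$ and a spin structure on $TN\oplus g^*\lambda$. Bordism of $\lambda$-manifolds defines a homology theory $\Omega_*(-)$.

\begin{lemma}\label{lem:bordism}
If $F$ is free of rank $m$ and $F\to G$ is an isomorphism on integral homology, then $\Omega_4(BG)\to\Omega_4(\pt)$ is an isomorphism.
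\end{lemma}

\begin{proof}
We have $\Omega_4(BG)\cong\Omega_4(BF)\cong\Omega_4(\pt)\oplus\Omega_3(\pt)^m$, so we need $\Omega_3(\pt)=0$. We use the spectral sequence $H_a(Z;\Omega_b^{\rm Spin})\Rightarrow\Omega_{a+b}(\pt)$. In both categories the coefficients are $\Z,\Z/2,\Z/2,0$ for $b=0,1,2,3$. So the only term of total degree 3 is $E^2_{2,1}=H_2(Z;\Z/2)$.

Put $w=w_2(\lambda)$. By \cite{Tei93}, the differentials $E^2_{4,0}\to E^2_{2,1}\to E^2_{0,2}$ are dual to $Sq^2+w$. The first is precomposed with reduction mod 2, which is onto here. The dual sequence
\[H^0(Z;\Z/2)\xrightarrow{\ 1\mapsto w\ }H^2(Z;\Z/2)\xrightarrow{\ u\mapsto u(u+w)\ }H^4(Z;\Z/2)\]
is exact because $H^*(Z;\Z/2)$ is a polynomial ring. Hence $E^3_{2,1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A slice link has infinite depth by Section~\ref{subsec:lcs}. Conversely, suppose that $\delta(\Sigma)=\infty$. Then $G=\pi/\gamma_\omega\pi$ is finitely generated and parafree. By Theorem~\ref{thm:parafree}, $G$ is finitely presented and the meridian map $F\to G$ is an isomorphism on integral homology.

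\emph{Step 1: a bordism with fundamental group $G$.}
Since $\Sigma$ is nullhomologous, $g$ extends over $T$. Since $T$ has only 3-handles, the spin structure on $TX\oplus g^*\lambda$ extends too. Thus $M$ is a $\lambda$-manifold bordant to $X$. By Lemma~\ref{lem:bordism}, there is a $\lambda$-bordism $W$ from $M$ to $X$ over which the map $M\to BG$ extends. We may take $W$ connected.

The map $\pi_1(W)\to G$ is onto. Its kernel is normally generated by finitely many elements because $G$ is finitely presented. We kill these by surgery on circles, framed so that the spin structure extends. Call a $\lambda$-bordism $W$ from $M$ to $X$ \emph{admissible} if $\pi\to G$ extends to an isomorphism $\pi_1(W)\cong G$. We have shown that one exists.

\emph{Step 2: the associated cobordism from $X$ to $X$.}
For admissible $W$, let $V=T\cup_MW$. Write $X_0\subset T$ and $X_1\subset W$ for its boundary components, each a copy of $X$. The link $\Sigma\subset X_0$ bounds disjoint 3-balls in $V$.

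The manifold $V$ is obtained from $W$ by attaching 2-handles along the meridians. These normally generate $G$ and form a basis of $H_1(G)$. Hence $\pi_1(V)=1$, and $H_2(W)\to H_2(V)$ is an isomorphism. Since $H_2(G)=0$, Hopf's theorem shows that every class in $H_2(V)$ is represented by a 2-sphere in $W$. By general position we may take the sphere to be embedded.

Let $K$ be the kernel of $g_*\colon H_2(V)\to H_2(Z)=H_2(X)$. The inclusions of $X_0$ and $X_1$ induce sections $i_0$ and $i_1$ of $g_*$. We claim that $i_0=i_1$. Given $h\in H_2(X)$, choose $\alpha\in H^2(Z)$ with $g^*\alpha\cap[X]=h$. The boundary of $g^*\alpha\cap[V]\in H_3(V,\partial V)$ is $\pm(h,-h)\in H_2(X_0)\oplus H_2(X_1)$, so $i_0h=i_1h$. It follows that
\begin{equation}\label{eq:K}
K\cong H_2(V,X_0)\cong H_2(V,X_1)\cong H_2(V,\partial V).
\end{equation}

\emph{Step 3: killing $K$.}
We follow Kervaire and Milnor \cite[Section 5]{KM63}. The class $w_2(V)=g^*w_2(\lambda)$ vanishes on $K$. So any $x\in K$ is represented by an embedded $S^2\times D^3$ in the interior of $W$. Surgery on it gives another admissible bordism: the map $g$ extends because $x\in K$, the spin structure extends because $S^2$ is simply connected, and the fundamental group is unchanged. Let $V'$ and $K'$ be the new manifold and kernel.

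Let $V^\circ=V\setminus(S^2\times\mathring D^3)$, and let $K^\circ$ be the kernel of $g_*$ on $H_2(V^\circ)$. The two factors of the new boundary component $S^2\times S^2$ give classes $e,e'\in K^\circ$, with $e$ mapping to $x$, and
\[K=K^\circ/\langle e'\rangle,\qquad K'=K^\circ/\langle e\rangle.\]

Suppose first that $x$ generates an infinite cyclic summand of $K$. By \eqref{eq:K} and duality, some class in $H_3(V)$ has intersection number 1 with $x$. The exact sequence
\[H_3(V)\longrightarrow H_3(V,V^\circ)\cong\Z\longrightarrow H_2(V^\circ),\]
in which the generator of $\Z$ maps to $e'$, then shows that $e'=0$. So $K'=K/\langle x\rangle$. Surgeries of this kind replace $K$ by its torsion subgroup.

Suppose next that $K$ is finite and $x\neq0$. Then $e=qe'$ in $H_2(V^\circ;\Q)$ for some $q\in\Q$. The kernel of $H_2(\partial V^\circ;\Q)\to H_2(V^\circ;\Q)$ is isotropic for the intersection form of $\partial V^\circ$. Since $(e-qe')^2=\pm2q$, we get $q=0$. Since $e\cdot e'=\pm1$, the class $e'$ does not lie in this kernel. So in $K^\circ$ the class $e$ is torsion and $e'$ has infinite order. Hence $e'$ has infinite order in $K'$, and the torsion subgroup of $K'$ injects into $K'/\langle e'\rangle=K/\langle x\rangle$. It is therefore smaller than $K$. Alternating the two kinds of surgery, we reach $K=0$.

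\emph{Step 4: conclusion.}
Now $H_j(V,X_0)=H_j(V,X_1)=0$ for $j\leq2$ by \eqref{eq:K}, and then for all $j$ by duality. So $V$ is an $h$-cobordism, and it induces the identity because $i_0=i_1$. By Theorem~\ref{thm:kreck}, $V\cong X\times[0,1]$ rel boundary. All surgeries took place in $W$, away from the 3-balls in $T$. Thus $\Sigma$ is slice.
\end{proof}

\subsection{Links in definite manifolds}

To bound the depth from below we compare Euler characteristics and signatures of finite covers, in the manner of Hausmann and Weinberger \cite{HW85}.

\begin{proposition}\label{prop:definite}
Let $\Sigma\subset X$ be a nullhomologous 2-link. Suppose that $b^-(M')\geq d\,b^-(X)$ for every connected finite cover $M'\to M$, where $d$ is the degree. Then $\delta(\Sigma)=\infty$.
\end{proposition}

\begin{proof}
A closed, connected, oriented 4-manifold satisfies $\chi-\sigma=2(1-b_1+b^-)$. Both $\chi$ and $\sigma$ are multiplicative in finite covers; see \cite{Sch70} for the topological category. Since $\chi(M)=\chi(X)-2m$ and $\sigma(M)=\sigma(X)$, we obtain
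\begin{equation}\label{eq:b1}
b_1(M')=1+d(m-1)+b^-(M')-d\,b^-(X)\geq1+d(m-1).
\end{equation}

Each map $F/F^{(i)}\to\pi/\pi^{(i)}$ is onto, and we show by induction that it is bijective. Suppose this holds for $i$, and let $d$ be the common order. Then $F^{(i)}/F^{(i+1)}\to\pi^{(i)}/\pi^{(i+1)}$ is onto. Its source has dimension $1+d(m-1)$ over $\Fp$, by Schreier's formula. Its target is $H_1(M';\Fp)$ for a cover $M'$ of degree $d$, and so has at least that dimension by \eqref{eq:b1}. The map is therefore bijective, which completes the induction.

Thus $F\to\pi$ is a $p$-equivalence. Given $w\in F\setminus\gamma_kF$, choose a finite $p$-group quotient of $F/\gamma_kF$ in which $w$ survives. The quotient map extends over $\pi$ and kills $\gamma_k\pi$, so the image of $w$ is not in $\gamma_k\pi$. Hence the surjection $F/\gamma_kF\to\pi/\gamma_k\pi$ is injective for every $k$.
\end{proof}

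\subsection{Links in indefinite manifolds}

Our examples are distinguished by the invariant used in \cite{MS26}. Instead of spinning, we introduce a relation by removing a circle, as in Kervaire's realization of knot groups \cite{Ker65}.

\begin{proposition}\label{prop:examples}
Suppose that $X$ contains an embedded, homologically essential 2-sphere $S$ of square zero. For all $n\geq m\geq2$, there is a nullhomologous $m$-component 2-link $\Sigma_n\subset\nu S$ of depth $n$ whose proper sublinks are unlinks. It is smooth if $X$ and $S$ are.
\end{proposition}

\begin{proof}
Let $U\subset S^4$ be the $m$-component unlink, with group $F=\langle x_1,\dots,x_m\rangle$. Let $w_n$ be the right-normed commutator of the $n$ letters $x_1,\dots,x_1,x_2,\dots,x_m$, in which $x_1$ is repeated $n-m+1$ times. The monomial $X_1^{n-m+1}X_2\cdots X_m$ has coefficient $\pm1$ in its Magnus expansion. So every nonzero power of $w_n$ lies in $\gamma_nF\setminus\gamma_{n+1}F$.

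Choose a smooth circle $c\subset E_U$ representing $w_n$. Circles in $S^4$ are unknotted, so $E_c\cong S^2\times D^2$. Identify $E_c$ with $\nu S$, and let $\Sigma_n\subset X$ be the image of $U$.

Setting any $x_j$ equal to 1 kills $w_n$. Hence $c$ is nullhomotopic in the complement of any proper sublink $U'\subset U$, and so is isotopic there to a small circle. It follows that $U'$ bounds disjoint 3-balls in $E_c$. Thus the proper sublinks of $\Sigma_n$ are unlinks, and in particular $\Sigma_n$ is nullhomologous.

The exterior of $\Sigma_n$ is $(E_U\setminus\nu c)\cup_{S^2\times S^1}E_S$. By van Kampen's theorem, its group $\pi$ is obtained from $F*\pi_1(E_S)$ by identifying $w_n$ with a meridian $\mu$ of $S$. The group $H_1(E_S)$ is generated by $\mu$ and has finite order $d\geq1$, the divisibility of $[S]$. A nilpotent group with cyclic abelianization is cyclic, so every map from $\pi_1(E_S)$ to a nilpotent group factors through $H_1(E_S)$. Consequently
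\[\pi/\gamma_k\pi\cong F/\ncl{w_n^d}\gamma_kF\qquad\text{for all }k.\]
This is $F/\gamma_kF$ for $k\leq n$, and a proper quotient of it for $k>n$. So $\delta(\Sigma_n)=n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\main*

\begin{proof}
If $X$ is definite, orient it so that $b^-(X)=0$. Then the hypothesis of Proposition~\ref{prop:definite} holds for every nullhomologous 2-link, and Theorem~\ref{thm:criterion} gives (1).

If $X$ is indefinite, its unimodular intersection form has a nonzero class $\alpha$ of square zero. We apply Theorem~\ref{thm:LW} to $2\alpha$. The inequality reads $b_2(X)\geq|\sigma(X)|$, which is true. The class $2\alpha$ is characteristic only if $X$ is spin, and in that case $\mathrm{ks}(X)\equiv\sigma(X)/8\pmod 2$. So $X$ contains a locally flat, homologically essential sphere of square zero. The links $\Sigma_n$ of Proposition~\ref{prop:examples} have distinct finite depths, and they are smooth if we begin with a smooth sphere. This proves (2).
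\end{proof}

Corollary~\ref{cor:S4} is the case $X=S^4$.

We have not determined which smooth indefinite manifolds contain \emph{smooth} non-slice nullhomologous links. Some extra hypothesis in (2) is necessary unless the $11/8$ conjecture fails. That conjecture asserts that $b_2\geq\frac{11}{8}|\sigma|$ for all closed smooth spin 4-manifolds. Let $X$ be the K3 surface, oriented so that $\sigma(X)=16$ and $b^-(X)=3$. For a smooth nullhomologous link in $X$, a degree $d$ cover $M'$ of $M$ is smooth and spin with signature $16d$, so the conjecture gives $b^-(M')\geq3d$. By Proposition~\ref{prop:definite} and Theorem~\ref{thm:criterion}, the conjecture therefore implies that every smooth nullhomologous 2-link in K3 is slice.

\subsection{Higher dimensions}

Theorem~\ref{thm:parafree} also extends Kervaire's theorem on even-dimensional knots to links.

\begin{theorem}
For every $n\geq1$, the components of any smooth link of $2n$-spheres in $S^{2n+2}$ bound disjoint smooth balls in $B^{2n+3}$.
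\end{theorem}

\begin{proof}
By Corollary~\ref{cor:S4} we may assume that $n\geq2$. Put $q=2n+2$. The link exterior has $H_1\cong\Z^m$ and $H_2=0$, so $G=\pi/\gamma_\omega\pi$ is parafree by \cite{Sta65}. By Theorem~\ref{thm:parafree}, $BF\to BG$ is a homology equivalence. Since $G$ is finitely presented and $\cd G\leq2$, we may also take $BG$ to have finite skeleta.

By \cite{Ker65}, the $j$th component bounds a ball $\Delta_j\subset B^{q+1}$, although these balls may meet one another. Attach disjoint copies of the handles $\nu\Delta_j$ to a collar of $S^q$. This gives a cobordism $T$ from $S^q$ to a manifold $M$ with $\pi_1(M)=\pi$, and $T$ inherits a framing from $B^{q+1}$. Let $\phi_j\colon BG\to S^1$ be dual to the $j$th meridian. Then $(M,\phi_j)$ is framed null-bordant, by the union of $E_{\Delta_j}$ with the other handles. The $\phi_j$ induce an injection $\Omega_q^{\rm fr}(BG)\cong\Omega_q^{\rm fr}(BF)\to\bigoplus_j\Omega_q^{\rm fr}(S^1)$. So $M$ bounds a framed manifold $W$ over $BG$.

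By surgery below the middle dimension, we arrange that $W\to BG$ is $(n+1)$-connected. As before, $V=T\cup_MW$ is simply connected and $H_k(W)\cong H_k(V)$ for $k\geq2$. Since $H_k(G)=0$ for $k\geq2$, the manifold $V$ is $n$-connected. By the relative Hurewicz theorem for $(BG,W)$, the map $\pi_{n+1}(W)\to\pi_{n+1}(V)$ is onto.

By \cite[Sections 5 and 6]{KM63}, a finite sequence of framed surgeries on $(n+1)$-spheres makes $V$ contractible. Homotopic embeddings of $S^{n+1}$ in a simply-connected $(2n+3)$-manifold are isotopic \cite{Hae61}, so the first surgery can be performed in $W$. Afterwards $W\to BG$ is still $(n+1)$-connected, so the same applies to each later surgery. By the $h$-cobordism theorem, the resulting manifold with a small ball removed is $S^q\times[0,1]$. The extended cores of the handles of $T$ are the required balls.
\end{proof}

\end{document}
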